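\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\vol}{vol}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Exponential lower bounds for all methods based on\\ split or polynomial disjunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many disjunctions are needed to certify that a polytope has no integer point, with no restriction on how they are combined. We give explicit polytopes in dimension $n=3m+2$, with $O(n)$ inequalities and $O(n)$-bit coefficients, that have no integer point and cannot be covered by fewer than $2^m$ split sets. This gives an exponential lower bound, on pure-integer programs of polynomial size, for every method that uses integrality only through split disjunctions. Besides branch-and-bound and cutting planes, this includes dag-like branch-and-cut with conflict learning and resolution over linear inequalities, with unrestricted coefficients. We then allow disjunctions ``$p(x)\le0$ or $p(x)\ge1$'' for integer-valued polynomials $p$ of degree $d$, and show that the number needed is $\exp(\Theta(n/d^2))$, up to polynomial factors. The bounds hold even if all reasoning over the reals and over the binary variables is free. The instances have general integer variables with exponentially large ranges, as any instance with a large covering number must.
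\end{abstract}

\section{Introduction}\label{sec:intro}

We are concerned with the pure-integer optimization problem
\begin{equation}\label{eq:IP}
\begin{array}{rl}
\max & \langle c,x\rangle\\
\textrm{s.t.} & x\in P\cap\Z^n,
\end{array}
\end{equation}
where $P\subseteq\R^n$ is a rational polytope. To solve~\eqref{eq:IP}, one has to certify that the part of $P$ where the objective exceeds the optimum contains no integer point. We therefore concentrate on certificates of infeasibility; Remark~\ref{rem:opt} gives the optimization version.

\paragraph{Disjunctions.} Both branching and the standard general-purpose cutting planes rest on one fact: an integer cannot lie strictly between $0$ and $1$.

\begin{definition}\label{def:disj}
A real polynomial $p$ in $n$ variables is \emph{integer-valued} if $p(\Z^n)\subseteq\Z$. Its \emph{disjunction} and its \emph{gap} are the complementary sets
\[
D_p:=\{x: p(x)\le0\}\cup\{x:p(x)\ge1\},\qquad X_p:=\{x: 0<p(x)<1\}.
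\]
We write $\D_d$ for the family of all $D_p$ with $p$ integer-valued of degree at most $d$.
\end{definition}

Thus $\D_1$ consists of the split disjunctions of Cook, Kannan and Schrijver~\cite{CKS}, and their gaps are the open \emph{split sets}. If one adds an integer variable for each monomial of degree at most $d$, then every split disjunction of the lifted space gives a member of $\D_d$.

\paragraph{Proofs with reuse.} Basu, Conforti, Di Summa and Jiang~\cite{BCDJ} compare branch-and-bound (BB), cutting plane (CP) and branch-and-cut (BC) proofs built from one family of disjunctions. All of these proofs are trees. A solver, however, may learn a conflict in one subtree and use it in another, restart, or merge subproblems. The next definition allows all of this.

\begin{definition}\label{def:derivation}
Let $C\subseteq\R^n$ and let $\D$ be a family of disjunctions. A \emph{derivation for $C$ based on $\D$} is a sequence of statements about a point $x\in\R^n$, ending with the false statement, with the following property. For each statement there is a $D\in\D$ such that the statement holds at every \emph{real} point of $C\cap D$ that satisfies the earlier statements. The \emph{length} is the number of statements.
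\end{definition}

\begin{example}\label{ex:systems}
The following are derivations.
\begin{enumerate}
\item BB, CP and BC proofs of infeasibility. List the nodes from the leaves to the root, and for each node state that $x$ is not in its relaxation. This applies to Chv\'atal--Gomory cuts, split cuts and mixed-integer rounding cuts, and to Stabbing Planes~\cite{SP}. It also applies when the nodes form a directed acyclic graph (dag).
\item Proofs in Kraj\'{\i}\v{c}ek's system R(CP)~\cite{Kra}, taken over general integer variables. Its lines are disjunctions of linear inequalities, so it can express learned conflicts. Each rule is valid over the reals once one split disjunction is given.
\item Proofs that add, multiply and round polynomial inequalities and use sums of squares. They are based on $\D_d$ if rounding is applied only in degree at most $d$.
\end{enumerate}
\end{example}

\begin{definition}
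The \emph{covering number} $\chi_d(C)$ is the least number of gaps of disjunctions in $\D_d$ whose union contains $C$.
\end{definition}

A point of $C$ that lies in all the disjunctions of a derivation would satisfy all its statements, including the last. Hence
\begin{equation}\label{eq:length}
\textrm{every derivation for $C$ based on $\D_d$ has length at least $\chi_d(C)$.}
\end{equation}

Covering was used for lower bounds by Dash, Dobbs, G\"unl\"uk, Nowicki and \'Swirszcz~\cite{DDGNS}. They built lattice-free sets with $\chi_1=2^{\Omega(n)}$ out of exponentially many pieces, and~\cite[Section 4]{BCDJ} points to these sets as hard instances for general splits. The BB lower bounds in~\cite{DT,DDM} use exponentially many constraints, or continuous variables on which one may not branch.

For pure-integer programs of polynomial size, the lower bounds we know all restrict the shape of the proof. They are due to Pudl\'ak~\cite{Pud} and Dash~\cite{Dash} for CP, to Fleming et al.~\cite{Fle} for BB with small coefficients, and to Gl\"aser and Pfetsch~\cite{GP} for BB in general. Kraj\'{\i}\v{c}ek~\cite{Kra} treats R(CP) with few inequalities per line and small coefficients. For proofs that round polynomial inequalities, the size lower bounds we know are for trees~\cite{BPS,LS,dREGR}. We are not aware of an earlier superpolynomial lower bound for unrestricted dag-like BB on any pure-integer program of polynomial size.

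\section{Main Results}

Table~\ref{tab:results} places the results next to earlier work.

\begin{table}[htbp]
\centering
\begin{tabular}{|l|l|l|l|l|}
\hline
& Proofs & Disjunctions & Instances & Lower bound\\
\hline
\cite{DDGNS} & arbitrary & splits & exponentially many pieces & $2^{\Omega(n)}$\\
\cite{Pud,Dash} & CP & splits & polynomial size, 0/1 & $2^{n^{\Omega(1)}}$\\
\cite{GP} & trees & splits & polynomial size, 0/1 & $2^{n^{1/6-\epsilon}}$\\
\hline
Thm.~\ref{thm:linear} & arbitrary & splits & polynomial size, integer & $2^{(n-2)/3}$\\
Thm.~\ref{thm:poly} & arbitrary & degree $d$ & polynomial size, integer & $\exp(\Omega(n/d^2))/(2d)$\\
\hline
\end{tabular}
\caption{Lower bounds for certifying that a polytope in $\R^n$ has no integer point. ``Arbitrary'' means that the bound holds for all derivations.}\label{tab:results}
\end{table}

\paragraph{The instances.} For $m\ge1$ put
\[
K:=2^{m+1},\qquad q:=4(m+2)K,\qquad R:=qK .
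\]
The polytope $P_m$ has variables $y_0,\dots,y_m$, $t_0,\dots,t_m$ and $z_1,\dots,z_m$, all required to be integer. It is defined by
\begin{equation}\label{eq:Pm}
\begin{array}{ll}
|y_0-qt_0|\le K,\qquad |y_m-q/2|\le K,&\\[2pt]
|y_j-y_{j-1}-qt_j|\le K+2Rz_j,& j=1,\dots,m,\\[2pt]
|y_j+y_{j-1}-qt_j|\le K+2R(1-z_j),& j=1,\dots,m,\\[2pt]
|y_{j-1}|\le R,\qquad 0\le z_j\le1,& j=1,\dots,m.
\end{array}
\end{equation}
Modulo $q$, the constraints say that $y_0$ is close to $0$, that $y_j$ is close to $\pm y_{j-1}$ with the sign chosen by $z_j$, and that $y_m$ is close to $q/2$. There are $n=3m+2$ variables and $8m+4$ inequalities, each with at most four nonzero coefficients. The encoding length is $O(m^2)$.

The lower bounds hold already for the smaller set
\[
C_m:=\{(y,t,z)\in P_m: z\in\{0,1\}^m\}.
\]
So they survive if the integrality of $z$ is free. In particular, one may add lift-and-project, Lov\'asz--Schrijver, Sherali--Adams or Lasserre cuts of any level on the binary variables, at any point of the proof.

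\paragraph{Split disjunctions.}

\begin{theorem}\label{thm:linear}
The polytope $P_m$ has no integer point, and $\chi_1(C_m)=2^m$. Consequently, every derivation for $P_m$ or $C_m$ based on split disjunctions has length at least $2^m$.
\end{theorem}

In terms of the encoding length $L$ the bound is $2^{\Omega(\sqrt L)}$. For trees on 0/1 programs,~\cite{GP} gives $2^{L^{1/12-\epsilon}}$. Polynomially many \emph{rounds} of split cuts always suffice, by a recent theorem of Bhardwaj and Narayanan~\cite{BN}. On $P_m$ these rounds must involve exponentially many different disjunctions.

\paragraph{Polynomial disjunctions.} One may hope to escape Theorem~\ref{thm:linear} by branching or cutting on products of variables. The next theorem determines how much this helps.

\begin{theorem}\label{thm:poly}
Let $d\ge1$ and $m\ge20000\,d^2$. Then
\[
\chi_d(C_m)\ \ge\ \frac1{2d}\exp\Big(\frac{m}{20000\,d^2}\Big).
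\]
Conversely, $\chi_d(P_m)\le m+\lceil m\exp(3m/d^2)\rceil$ for all $m\ge1$ and $d\ge2$.
\end{theorem}

Thus $2^{\Omega(n)}$ steps are needed for every fixed degree, and $2^{n^{\Omega(1)}}$ steps for degree up to $n^{1/2-\epsilon}$. Stronger disjunctions, such as those behind multi-row cuts, are covered too.

\begin{corollary}\label{cor:multi}
Allow each step of a derivation for $C_m$ to use a disjunction
\[
\{x:(p_1(x),\dots,p_r(x))\notin B\},
\]
where the $p_i$ are integer-valued of degree at most $d$ and $B\subseteq\R^r$ is convex with $B\cap\Z^r=\emptyset$. Then the length is at least $\chi_d(C_m)/r^{O(r)}$. In particular, for fixed $d$ it is $2^{\Omega(n)}$ as long as $r=o(n/\log n)$.
\end{corollary}

\paragraph{New integer variables.} What does help is to introduce integer variables that are not polynomials in the old ones. Let $Q_m$ be obtained from $P_m$ by adding integer variables $v_0,\dots,v_m$ and the constraints $|y_j-qv_j|\le q/2$. Every integer $y_j$ admits such a $v_j$, so this is a valid reformulation.

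\begin{theorem}\label{thm:new}
There is a BB proof of infeasibility for $Q_m$ that branches on $8m+5$ split disjunctions.
\end{theorem}

\paragraph{Scope.} A polytope in $[0,U]^n$ without integer points is covered by $nU$ split sets. So exponentially large ranges are necessary for results like ours, and our theorems give no lower bound for 0/1 programs. In particular, they do not settle the question of R(CP) lower bounds for CNF formulas, listed as open in~\cite{HS}. Large numbers play a comparable role in the dag-like lower bound of Part and Tzameret~\cite{PT} for resolution over linear equations.

\section{Proofs of main results}

For each binary $z$, the corresponding slice of $P_m$ is thin in one integer direction, which depends on $z$, and exponentially wide along the hyperplane orthogonal to it. A gap can occupy a noticeable part of the slice only if it is aligned with that direction, and we show that one gap is aligned with few slices. The plan of forcing a separate disjunction for each of many pieces comes from~\cite{DDGNS}. The new points are that all the pieces fit into $O(m)$ inequalities, and that the argument extends to polynomials.

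\subsection{Preliminaries}

Fix $z\in\{0,1\}^m$. Let $N:=2m+2$ and $F_z:=\{(y,t)\in\R^N:(y,t,z)\in P_m\}$. Define
\[
\sigma_j:=1-2z_j\quad(1\le j\le m),\qquad s_j:=\prod_{i=j+1}^m\sigma_i\quad(0\le j\le m).
\]
Thus $s_m=1$ and $s_{j-1}=s_j\sigma_j$, so the vector $s=s(z)$ determines $z$. Put
\[
e_0:=y_0-qt_0,\qquad e_j:=y_j-\sigma_jy_{j-1}-qt_j\quad(1\le j\le m),
\]
and
\[
u_z(y,t):=\Big(\frac{y_0}R,\dots,\frac{y_{m-1}}R,\ \frac{y_m-q/2}K,\ \frac{e_0}K,\dots,\frac{e_m}K\Big).
\]

\begin{lemma}\label{lem:slice}
The following hold.
\begin{enumerate}
\item $u_z$ is an affine bijection of $\R^N$ that maps $F_z$ onto $[-1,1]^N$.
\item $\frac14\le\langle s,t\rangle\le\frac34$ on $F_z$.
\item The hyperplane $\{(y,t):\langle s,t\rangle=0\}$ is spanned by a set $G_z$ of integer vectors such that translation by any $g\in G_z$ changes at most three coordinates of $u_z$, each by at most $1/K$.
\end{enumerate}
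\end{lemma}

\begin{proof}
1. The value of $u_z$ determines $y$ and then $t$. For each $j\ge1$, one of the two constraints in~\eqref{eq:Pm} that involve $t_j$ reads $|e_j|\le K$. The other follows from this one and $|y_{j-1}|\le R$.

2. Since $s_j\sigma_j=s_{j-1}$, the sum $\sum_{j=0}^ms_je_j$ telescopes to $y_m-q\langle s,t\rangle$. Hence $|q\langle s,t\rangle-q/2|\le(m+2)K=q/4$ on $F_z$.

3. Take the $m+1$ unit vectors of the variables $y_j$. The one for $y_j$ changes only $y_j$, $e_j$ and, if $j<m$, $e_{j+1}$, each by $\pm1$. For $0\le j<m$, take also the vector that adds $q$ to $y_j$, adds $1$ to $t_j$, and adds $-\sigma_{j+1}$ to $t_{j+1}$. It leaves every $e_i$ unchanged and changes $y_j/R$ by $1/K$. It lies in the hyperplane because $s_j=s_{j+1}\sigma_{j+1}$. These $2m+1=N-1$ vectors are linearly independent.
\end{proof}

We say that a set $X\subseteq\R^n$ \emph{occupies a fraction $\alpha$ of $F_z$} if $\vol\{(y,t)\in F_z:(y,t,z)\in X\}=\alpha\vol(F_z)$. By Lemma~\ref{lem:slice}, this fraction can be computed in the cube $[-1,1]^N$.

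The rest of this subsection is needed only for Theorem~\ref{thm:poly}. We assume $m\ge20000\,d^2$ and set
\[
\delta:=\exp\big(-m/(20000\,d^2)\big).
\]
We use the following classical facts. The first is the Remez inequality of Brudnyi and Ganzburg~\cite{BG}. The second is the extremal property of Chebyshev polynomials, applied on lines through the origin.

\begin{lemma}\label{lem:remez}
Let $f$ be a real polynomial of degree at most $d$ on $\R^N$.
\begin{enumerate}
\item If $|f|\le1$ on a measurable subset of $[-1,1]^N$ of volume at least $\alpha2^N$, where $\alpha>0$, then $|f|\le(4N/\alpha)^d$ on $[-1,1]^N$.
\item If $|f|\le1$ on $[-1,1]^N$ and $\lambda\ge1$, then $|f|\le(2\lambda)^d$ on $[-\lambda,\lambda]^N$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:rigid}
Let $p$ be integer-valued of degree at most $d$, and suppose that $X_p$ occupies at least a fraction $\delta$ of $F_z$. Then there is a nonconstant univariate polynomial $f$ such that $p(y,t,z)=f(\langle s,t\rangle)$ for all $(y,t)\in\R^N$.
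\end{lemma}

\begin{proof}
Write $p_z(y,t):=p(y,t,z)$. Apply Lemma~\ref{lem:remez} to $p_z\circ u_z^{-1}$, with $\lambda=m^2$. Since $8N\le m^2$, at every point with $\|u_z\|_\infty\le m^2$ we get
\[
|p_z|\le(8Nm^2/\delta)^d\le M:=(m^4/\delta)^d .
\]
From $d\le\sqrt m/141$ and $\log_2m\le\sqrt m$ we obtain $\log_2M\le 4m/141+m/10000<m/30$. So the integer $T:=\lfloor K/d\rfloor$ satisfies $T/2>M\ge1$.

Fix $g\in G_z$ and a point $w=(y,t)\in\{0,1,\dots,d\}^N$. We have $\|u_z(w)\|_\infty\le4(m+2)d+1$. By Lemma~\ref{lem:slice}, for $0\le i\le K$,
\[
\|u_z(w+ig)\|_\infty\le4(m+2)d+2\le m^2 .
\]
Hence $h(i):=p_z(w+ig)$ is an integer-valued polynomial of degree at most $d$ with $|h(i)|\le M$ for $0\le i\le K$.

Suppose $h$ has degree $r\ge1$. Its $r$-th finite difference with step $1$ is a nonzero integer constant. Its $r$-th difference with step $T$ is $T^r$ times that constant. As $rT\le K$,
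\[
T^r\le\Big|\sum_{i=0}^r(-1)^{i}\binom ri h(iT)\Big|\le2^rM .
\]
This contradicts $T/2>M\ge1$. So $h$ is constant.

Therefore the polynomial $p_z(w+g)-p_z(w)$ vanishes for all $w\in\{0,\dots,d\}^N$. Its degree is at most $d$, so it is identically zero. A polynomial with period $g$ is constant on all lines parallel to $g$. Since $G_z$ spans the hyperplane $\langle s,t\rangle=0$, we conclude that $p_z=f(\langle s,t\rangle)$ for some polynomial $f$. If $f$ were constant, its value would be an integer and $X_p$ would occupy no part of $F_z$.
\end{proof}

The next lemma says that ratios of low-degree polynomials can agree with $s(z)$ only for few $z$. Its proof is the dimension argument of Smolensky~\cite{Smo}, applied to many blocks of variables at once.

\begin{lemma}\label{lem:count}
Let $W\subseteq\{0,1\}^m$, and let $b_0,\dots,b_m$ be real polynomials in $z$ of degree at most $d$. Suppose that $b_m(z)\ne0$ and $b_j(z)=s_j(z)b_m(z)$ for all $z\in W$ and all $j$. Then $|W|\le2\delta\,2^m$.
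\end{lemma}

\begin{proof}
We work in the variables $\sigma\in\{-1,1\}^m$, which does not change degrees. For $J\subseteq\{1,\dots,m\}$ write $\sigma_J:=\prod_{i\in J}\sigma_i$. Put
\[
\beta:=48d^2,\qquad \ell:=\lfloor m/\beta\rfloor\ge m/(96d^2),\qquad I_k:=\{(k-1)\beta+1,\dots,k\beta\}\quad(1\le k\le\ell),
\]
and let $I_0$ be the set of remaining indices.

The polynomial $A:=\prod_{k=1}^\ell b_{k\beta}$ has no zero on $W$. The monomials $\sigma_J$ span all real functions on $W$, and hence so do the functions $A\sigma_J$.

On $W$ we have $b_{(k-1)\beta}=b_{k\beta}\,\sigma_{I_k}$, and therefore
\[
b_{k\beta}\,\sigma_{I_k\cap J}=b_{(k-1)\beta}\,\sigma_{I_k\setminus J}.
\]
In each block, use the side with the shorter monomial. This shows that $A\sigma_J$ agrees on $W$ with a polynomial of degree at most
\[
\omega(J):=|I_0\cap J|+\sum_{k=1}^\ell\Big(d+\min\{|I_k\cap J|,|I_k\setminus J|\}\Big).
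\]
So, for any $\theta$, the functions on $W$ are spanned by the $\sigma_J$ with $|J|\le\theta$ together with the $A\sigma_J$ with $\omega(J)>\theta$. For a uniformly random $J$, this gives
\begin{equation}\label{eq:dim}
|W|/2^m\le\Pr[\,|J|\le\theta\,]+\Pr[\,\omega(J)>\theta\,].
\end{equation}

Let $Y$ be a sum of $\beta$ independent random signs. By H\"older's inequality,
\[
\mathbb E|Y|\ge(\mathbb EY^2)^{3/2}(\mathbb EY^4)^{-1/2}\ge\sqrt{\beta/3}=4d .
\]
Each minimum in $\omega(J)$ is distributed as $(\beta-|Y|)/2$. Hence $\mathbb E\,\omega(J)\le m/2-\ell d$, while $\mathbb E|J|=m/2$.

Choose $\theta:=m/2-\ell d/2$. Both $|J|$ and $\omega(J)$ change by at most $1$ when one index is added or removed. By the bounded differences inequality~\cite{McD}, such a function deviates from its mean by at least $\tau$ in a given direction with probability at most $\exp(-2\tau^2/m)$. With $\tau=\ell d/2$, each term on the right of~\eqref{eq:dim} is at most
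\[
\exp\big(-\ell^2d^2/(2m)\big)\le\exp\big(-m/(18432\,d^2)\big)\le\delta.\qedhere
\]
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
By Lemma~\ref{lem:slice}, the $2^m$ split sets $\{0<\langle s(z),t\rangle<1\}$ cover $C_m$. So $\chi_1(C_m)\le2^m$, and $P_m$ has no integer point.

Let $p$ be an affine function with integer coefficients. Call $p$ \emph{aligned} with $z$ if its vector of $(y,t)$-coefficients is a nonzero multiple of $(0,s(z))$. Since $s_m=1$ and $s(z)$ determines $z$, each $p$ is aligned with at most one $z$.

We claim that if $p$ is not aligned with $z$, then $X_p$ occupies at most a fraction $3/(2K)$ of $F_z$. If the $(y,t)$-coefficients all vanish, then $p$ is a constant integer on the slice and the fraction is $0$. Otherwise, some $g\in G_z$ is not orthogonal to the coefficient vector, so translation by $g$ changes $p$ by a nonzero integer. Write $p$ on the slice as an affine function of the coordinates $u_z$. By part 3 of Lemma~\ref{lem:slice}, some coordinate has a coefficient of absolute value at least $K/3$. Every line parallel to that coordinate axis meets $X_p$ in an interval of length at most $3/K$, while the cube has side $2$. This proves the claim.

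Now take fewer than $2^m$ split sets. Some $z$ is aligned with none of them. Together they occupy less than a fraction $2^m\cdot3/(2K)=3/4$ of $F_z$, so they do not cover $C_m$. The statement on derivations follows from~\eqref{eq:length}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We begin with the lower bound. Let $p$ be integer-valued of degree at most $d$. Let $W(p)$ be the set of $z$ such that $X_p$ occupies at least a fraction $\delta$ of $F_z$. By Lemma~\ref{lem:rigid}, $W(p)=W_1\cup\dots\cup W_d$, where for $z\in W_r$ we have $p(y,t,z)=f_z(\langle s(z),t\rangle)$ with $f_z$ of degree exactly $r$.

Fix $r$, and view $p$ as a polynomial in $(y,t)$ whose coefficients are polynomials in $z$. Let $b_m$ be the coefficient of $t_m^r$. For $j<m$, let $b_j$ be $1/r$ times the coefficient of $t_m^{r-1}t_j$. These polynomials have degree at most $d$. For $z\in W_r$, the part of $p$ of degree $r$ in $(y,t)$ is $\alpha\langle s,t\rangle^r$, where $\alpha\neq0$ is the leading coefficient of $f_z$. Hence $b_m(z)=\alpha$ and $b_j(z)=\alpha s_j(z)$. Lemma~\ref{lem:count} gives $|W_r|\le2\delta\,2^m$, and so $|W(p)|\le2d\delta\,2^m$.

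Take fewer than $1/(2d\delta)$ gaps. Some $z$ belongs to none of their sets $W(p)$. Each gap then occupies less than a fraction $\delta$ of $F_z$, so together they do not cover $C_m$.

\medskip
We turn to the upper bound. Let $V$ be the set of $z\in\{0,1\}^m$ such that the sums $S_j:=\sum_{i>j}\sigma_i$ satisfy $|S_j|\le d-1$ for all $j$. For uniformly random $z$, the sequence $S_m=0,S_{m-1},\dots,S_0$ is a simple random walk. The function $\varphi(a):=\cos(\pi a/(2d))$ vanishes at $\pm d$ and satisfies $\varphi(a-1)+\varphi(a+1)=2\cos(\pi/(2d))\varphi(a)$. Therefore
\[
|V|/2^m\ \ge\ \mathbb E[\varphi(S_0)\mathbf 1_V]\ =\ \cos^m(\pi/(2d))\ \ge\ \exp(-3m/d^2),
\]
where we used $\cos a\ge e^{-a^2}$ on $[0,\pi/4]$.

Let $\oplus$ denote addition modulo $2$, and choose $\lceil m\exp(3m/d^2)\rceil$ random translates $V\oplus a$ with $a\in\{0,1\}^m$. They miss a given point with probability at most $e^{-m}<2^{-m}$. So some choice of translates covers $\{0,1\}^m$.

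Fix one translate. Let $k_j(z):=\sum_{i>j}\big(a_i+(1-2a_i)z_i\big)$. This is an affine function with integer coefficients. For binary $z$ it counts the ones of $z\oplus a$ after position $j$, so $s_j(z)=s_j(a)(-1)^{k_j(z)}$. On $V\oplus a$, the values of $k_j$ lie among $d$ consecutive integers. By Newton interpolation, there is an integer-valued polynomial $h_j$ of degree at most $d-1$ with $h_j(k)=(-1)^k$ on those integers. Then
\[
p:=\sum_{j=0}^m s_j(a)\,h_j(k_j(z))\,t_j
\]
is integer-valued of degree at most $d$, and it equals $\langle s(z),t\rangle$ for all $z\in V\oplus a$. By Lemma~\ref{lem:slice}, $X_p$ contains all of these slices. So one gap per translate covers $C_m$, and the $m$ gaps $\{0<z_j<1\}$ cover the rest of $P_m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multi}]
Since $C_m$ is bounded, we may assume that $B$ is bounded. It was observed in~\cite{DDGNS} that $B$ is covered by a number $H(r)$ of split sets that depends only on $r$. We recall the argument to get the bound.

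By the flatness theorem~\cite{BLPS}, $B$ has width $O(r^{3/2})$ in some nonzero integer direction. So $O(r^{3/2})$ split sets cover $B$, except for its sections by $O(r^{3/2})$ lattice hyperplanes. Each section is covered by $H(r-1)$ split sets of its hyperplane, and these extend to split sets of $\R^r$. With $H(1)=1$, this gives $H(r)=r^{O(r)}$.

The preimage of a split set under $(p_1,\dots,p_r)$ is the gap of an integer-valued polynomial of degree at most $d$. So each step excludes a part of $C_m$ that is covered by $H(r)$ gaps, and the argument for~\eqref{eq:length} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:new}]
Put $\rho_j:=y_j-qv_j$. We build a path in the tree whose node after stage $j$ satisfies $|\rho_j|\le(j+1)K$.

At stage $j$, branch twice on $\rho_j$. This gives the next node of the path and two side nodes, one with $\rho_j\ge(j+1)K+1$ and one with $\rho_j\le-(j+1)K-1$. If $j\ge1$, branch on $z_j$ in each side node. In the resulting nodes $\sigma_j$ is fixed, $|e_j|\le K$, and
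\[
q\,(t_j-v_j+\sigma_jv_{j-1})=\rho_j-\sigma_j\rho_{j-1}-e_j .
\]
For $j=0$ the same holds without the terms of index $-1$. The right-hand side has the sign of $\rho_j$, and its absolute value lies between $1$ and $q/2+(j+1)K<q$. So one split disjunction closes each of these nodes.

Stage $0$ uses four disjunctions and every later stage uses eight. At the end of the path, $|qv_m-q/2|\le(m+2)K=q/4$. Branching on $v_m\le0$ or $v_m\ge1$ finishes the proof.
\end{proof}

\subsection{Some additional remarks}

\begin{remark}\label{rem:opt}
The bounds also hold for feasible optimization problems. Add a binary variable $x_0$, replace the constraint on $y_m$ by $|y_m-q/2|\le K+q(1-x_0)$, and maximize $x_0$. The origin is feasible and the optimal value is $0$. Setting $x_0=1$ turns any proof of optimality into a derivation for $P_m$.
\end{remark}

\begin{remark}
Large coefficients in the input are not essential. Each large coefficient can be replaced by $O(m)$ auxiliary variables, through repeated doubling and addition. This gives a system with $O(m^2)$ variables and all data in $\{0,\pm1,\pm2\}$. The auxiliary variables are integer affine functions of the original ones. So every disjunction in $\D_d$ pulls back to one in $\D_d$, and the lower bounds are unchanged.
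\end{remark}

\begin{remark}
The proofs of the lower bounds remain valid if an arbitrary function $\{0,1\}^m\to\Z$ of $z$ is added to each polynomial $p$. Indeed, they use only that $p$ is integer-valued on each slice, and the coefficients of monomials that involve $y$ or $t$. So, in contrast with Theorem~\ref{thm:new}, new integer variables that are functions of $z$ alone do not reduce the number of splits needed.
\end{remark}

\section{Future avenues of research}

The main question left open is whether dag-like BB with unrestricted split disjunctions needs superpolynomial size on some 0/1 program of polynomial size. Covering numbers cannot show this, so a proof must use the structure of the dag. General integer variables with polynomially bounded ranges form an intermediate case, which is also open to us.

By Theorem~\ref{thm:poly}, degree about $\sqrt n$ makes $P_m$ easy to cover. Are there polytopes of polynomial size whose covering number stays superpolynomial for degree $n^{1-\epsilon}$?

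Finally, Theorem~\ref{thm:new} shows that rounding a few linear forms into new integer variables can save an exponential factor over every method confined to the original variables. It would be useful to know when such variables can be found efficiently, and whether lower bounds are possible when only one round of them is allowed.

\end{document}
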